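\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{ethm}{Theorem}[section]
\newtheorem{ecor}[ethm]{Corollary}
\newtheorem{eprop}[ethm]{Proposition}
\newtheorem{elem}[ethm]{Lemma}
\theoremstyle{remark}
\newtheorem{erem}[ethm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\bP}{\bar\Pi}
\newcommand{\bV}{\bar V}
\newcommand{\bE}{\bar E}
\newcommand{\dv}{\operatorname{div}}

\title[A local L\'evy-Gromov inequality]{A local L\'evy-Gromov inequality and applications under a curvature-dimension condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Isoperimetric inequality, Li-Yau inequality, heat kernel bounds, Ricci curvature}

\begin{document}

\begin{abstract}
We establish a sharp finite-dimensional isoperimetric inequality for the heat kernel measures of a diffusion operator satisfying the $CD(\rho,n)$ condition with $\rho\geq0$. In positive curvature the semigroup is evaluated at a random time. Equality holds for every ball of the Euclidean space or of the sphere, whatever its centre and radius. The inequalities of Bakry-Ledoux, L\'evy-Gromov and Brendle are limit cases. The result seems new already for the Gaussian measure: for given measure and second moment, the perimeter is minimised by a ball, a half-space or the complement of a ball. On compact manifolds reversibility is not needed, and we obtain the L\'evy-Gromov inequality and optimal two-sided ultracontractive bounds for non-reversible diffusions.
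\end{abstract}

\maketitle

\section{Introduction}

A lower bound on the Ricci curvature can be read on the heat kernel measures $P_t(o,\cdot)$ of a Riemannian manifold, through inequalities which are called local since they hold at each point $o$ and time $t$. In non-negative curvature, D.~Bakry and M.~Ledoux~\cite{BL96} showed that these measures satisfy the Gaussian isoperimetric inequality of~\cite{borell,ST}:
\begin{equation}\label{eq-BL}
\mathrm{Per}_t(A)\geq\frac{1}{\sqrt{2t}}\,\cI\big(P_t1_A(o)\big).
\end{equation}
Here $\mathrm{Per}_t$ is the perimeter weighted by the heat kernel, and $\cI$ is the isoperimetric profile of the standard Gaussian measure. The local Poincar\'e and logarithmic Sobolev inequalities are consequences, see~\cite{BGL}. Versions of~\eqref{eq-BL} along geometric flows have recently been given in~\cite{koirala,xdli}.

The dimension $n$ does not appear in~\eqref{eq-BL}. It does in the Li-Yau inequality~\cite{LY}
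\begin{equation}\label{eq-LY}
\frac{|\nabla P_tf|^2}{P_tf}\leq\partial_tP_tf+\frac n{2t}P_tf,\qquad f>0,
\end{equation}
and in the dimensional logarithmic Sobolev inequalities of~\cite{BL06}, which D.~Bakry, F.~Bolley and I.~Gentil~\cite{BBG} extended to all curvature-dimension conditions $CD(\rho,n)$. In all these bounds it comes together with the time derivative $\partial_tP_tf$.

These local inequalities do not give the sharp finite-dimensional isoperimetric theorems. The first such theorem is the L\'evy-Gromov inequality~\cite{gromov}, which compares a manifold of positive curvature with the sphere; it was extended to weighted and non-smooth spaces in~\cite{bayle,milman,klartag,CM}. The second is the inequality of S.~Brendle~\cite{brendle}, see also~\cite{BK}, which compares a manifold of non-negative curvature with the Euclidean space. Reaching the finite-dimensional L\'evy-Gromov theorem from the semigroup has been a natural question since~\cite{BL96}, see~\cite{ledoux}. A related loss is pointed out in~\cite[Section~4.1]{BBG}. The ultracontractive bounds obtained there do not require reversibility, but they decay at the rate $\rho$, whereas the rate of the sphere is $\rho n/(n-1)$.

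\medskip

The purpose of this article is to prove \emph{a finite-dimensional form of~\eqref{eq-BL} which is an equality for all balls of the model space}. Under $CD(0,n)$ it reads as follows. Let $\bar P_t$ be the heat semigroup of $\R^n$, and let $B\subset\R^n$ be any ball, of radius $R$ and arbitrary centre, such that $\bar P_t1_B(0)=P_t1_A(o)$ at the time $t$ under consideration. Then
\begin{equation}\label{eq-intro}
\mathrm{Per}_t(A)+\frac tR\,\partial_tP_t1_A(o)\ \geq\ \overline{\mathrm{Per}}_t(B)+\frac tR\,\partial_t\bar P_t1_B(0).
\end{equation}
Letting $R\to\infty$ gives~\eqref{eq-BL}, and letting $t\to\infty$ gives Brendle's inequality.

Under $CD(n-1,n)$ a similar statement holds with spherical caps, once the semigroup is evaluated at the random time introduced by P.~Hartman and G.~S.~Watson~\cite{HW}. Its large time limit is the L\'evy-Gromov inequality for the invariant measure, which need not be reversible.

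\medskip

The proof is a maximum principle in which the variable is a set. We minimise the difference between the two sides of~\eqref{eq-intro} over $A$, $R$ and $t$, and then move the boundary of a minimiser at unit speed. For a fixed measure, this second variation is the classical way to obtain differential inequalities for the isoperimetric profile~\cite{BP,SZ,bayle}. It was combined with a maximum principle in time for the Ricci flow on surfaces in~\cite{hamilton,AB}, and with a penalisation by the barycentre in the Gauss space in~\cite{BBJ}. In our case the measure has no curvature bound of its own. What replaces it is the equation satisfied by its density, together with a choice of the functional for which the computation closes exactly.

\medskip

Section~\ref{sec-result} contains the statement and Section~\ref{sec-proof} its proof. In Section~\ref{sec-appli} we deduce the \emph{L\'evy-Gromov inequality} and the \emph{optimal ultracontractive bounds} without reversibility. Section~\ref{sec-comp} relates the result to earlier ones.

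\section{Main result}\label{sec-result}

\subsection{Diffusion operators and curvature-dimension condition}

Let $M$ be a smooth, connected and complete Riemannian manifold without boundary, with volume $dx$. Let $L=\Delta+X$ for a smooth vector field $X$. We always assume that \emph{$M$ is compact or $X$ is a gradient}. The $CD(\rho,n)$ condition means that
$$
\Gamma_2(f):=\tfrac12L|\nabla f|^2-\nabla f\cdot\nabla Lf\geq\rho|\nabla f|^2+\tfrac1n(Lf)^2
$$
for all smooth $f$. We take $\rho\geq0$ and a real number $n\geq2$. After scaling we can write
$$
m=n-1,\qquad\rho=mk,\qquad k\in\{0,1\}.
$$
If $k=1$ then $M$ is compact in both cases, by the weighted Myers theorem~\cite{qian}.

The semigroup $(P_t)$ generated by $L$ is Markov, has a smooth positive kernel, and satisfies~\eqref{eq-BL} and~\eqref{eq-LY}; see~\cite{BL96,BL06} and~\cite[Sections~6.7 and~8.5]{BGL}. These two inequalities are proved by pointwise interpolation along the semigroup, which on a compact manifold does not use symmetry.

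If $d$ is smooth and $|\nabla d|=1$ near a point, then at this point
\begin{equation}\label{eq-dist}
-\nabla d\cdot\nabla Ld=\Gamma_2(d)\geq mk+\frac{(Ld)^2}m .
\end{equation}
This follows, as in~\cite{BQ}, from $CD(\rho,n)$ applied to $\varphi(d)$, with $\varphi'=1$ and $\varphi''=Ld/m$ at the point.

For a measure $\nu$ with a smooth positive density, $\nu^+(A)$ denotes the integral of this density over the reduced boundary of $A$. It is $+\infty$ if $A$ does not have locally finite perimeter.

\subsection{Heat kernel measures and model balls}

Fix $o\in M$. Time will be measured by a parameter $\tau\in\R$, and we always write $\kappa=e^\tau$. Large $\tau$ corresponds to small time. We consider the probability measures
$$
\mu_\tau(A)=\EE\big[P_T1_A(o)\big].
$$
If $k=0$, then $T=1/(2\kappa)$ is deterministic. If $k=1$, then $T$ is the positive random variable such that
\begin{equation}\label{eq-HW}
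\EE\,e^{-vT}=\frac{I_{\sqrt{v+m^2/4}}(\kappa)}{I_{m/2}(\kappa)},\qquad v\geq0 .
\end{equation}
It exists because the modified Bessel function $I_\nu(\kappa)$ is a completely monotone function of $\nu^2$~\cite{HW}.

On $\R^n$, the measure $\mu_\tau$ is Gaussian, with density proportional to $e^{-\kappa|x-o|^2/2}$. On the sphere $\mathbb S^n$ it is the von Mises-Fisher measure, with density proportional to $e^{\kappa\,o\cdot x}$~\cite{HW}.

We now write down the measure and the perimeter of a ball in these two spaces, in a form which makes sense for real $n$. Let
$$
(S,C,D,\ell)=\begin{cases}(R,\ 1,\ R^2/2,\ \infty)&\text{if }k=0,\\(\sin R,\ \cos R,\ 1-\cos R,\ \pi)&\text{if }k=1,\end{cases}
$$
and let $\omega$ be the entire function
$$
\omega(z)=c_n\int_0^\pi e^{\sqrt z\cos\vartheta}\sin^{n-2}\vartheta\,d\vartheta,\qquad\omega(0)=1 .
$$
For $R\in(0,\ell)$ and $\lambda\in\R$ we set $\Theta=\kappa(D+\lambda C)$, $\beta=\kappa^2\lambda(2-k\lambda)$ and
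\begin{equation}\label{eq-model}
\bP(\tau,R,\lambda)=S^me^{-\Theta}\,\omega(\beta S^2),\qquad
\bV=\int_0^R\bP\,dR,\qquad h(\tau)=\int_0^\ell S^me^{-\kappa D}dR .
\end{equation}
A \emph{model ball} $B$ is given by its radius $R\in(0,\ell)$ and by the finite distance $\varrho\in[0,\ell]$ from its centre to the pole. Its measure and perimeter are
$$
\bar\mu_\tau(B)=\frac{\bV(\tau,R,D(\varrho))}{h(\tau)},\qquad\bar\mu^+_\tau(B)=\frac{\bP(\tau,R,D(\varrho))}{h(\tau)} .
$$
For integer $n$, the law of cosines shows that these are the values of $\mu_\tau$ and $\mu_\tau^+$ on such a ball of $\R^n$ or $\mathbb S^n$.

\subsection{Isoperimetric inequality under the $CD(\rho,n)$ condition}

\begin{ethm}[Local L\'evy-Gromov inequality]\label{thm-main}
Assume the $CD(mk,n)$ condition with $k\in\{0,1\}$ and $n\geq2$. Let $o\in M$, $\tau\in\R$, and let $A\subset M$ be a Borel set. Then, for every model ball $B$ of radius $R$ such that $\bar\mu_\tau(B)=\mu_\tau(A)$,
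\begin{equation}\label{eq-main}
\mu_\tau^+(A)\ \geq\ \bar\mu_\tau^+(B)+\frac{C(R)}{S(R)}\Big(\partial_\tau\mu_\tau(A)-\partial_\tau\bar\mu_\tau(B)\Big).
\end{equation}
Equality holds when $A=B$ is any ball of $\R^n$ (for $k=0$) or of $\mathbb S^n$ (for $k=1$).
\end{ethm}

For $k=0$ we have $\partial_\tau=-t\partial_t$, so that~\eqref{eq-main} is~\eqref{eq-intro}. On the model spaces themselves, the theorem solves an isoperimetric problem with two constraints.

\begin{ecor}[Dimensional Gaussian isoperimetry]\label{cor-gauss}
Let $n\geq2$ be an integer.
\begin{enumerate}
\item Let $\gamma$ be the standard Gaussian measure on $\R^n$ and $0<\gamma(A)<1$. There is a set $B$, which is a ball, a half-space or the complement of a ball, such that
$$
\gamma(B)=\gamma(A),\qquad\int_B|x|^2d\gamma=\int_A|x|^2d\gamma .
$$
For any such $B$ we have $\gamma^+(A)\geq\gamma^+(B)$.
\item Let $\nu$ be a von Mises-Fisher measure with pole $o$ on $\mathbb S^n$ and $0<\nu(A)<1$. There is a cap $B$ such that $\nu(B)=\nu(A)$ and $\int_Bo\cdot x\,d\nu=\int_Ao\cdot x\,d\nu$. For any such $B$ we have $\nu^+(A)\geq\nu^+(B)$.
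\end{enumerate}
\end{ecor}

\begin{proof}
Among sets of measure $\gamma(A)$, the second moment is smallest for the centred ball and largest for the complement of a centred ball. These two sets are joined by a continuous path of sets of the same measure, made of balls, a half-space and complements of balls. Hence $B$ exists. If $B$ is a ball, then the last term of~\eqref{eq-main} vanishes at $\tau=0$. If it is the complement of a ball we use the complement of $A$, and if it is a half-space we use~\eqref{eq-BL}. On the sphere the argument is the same, the centre of the cap moving from $o$ to $-o$.
\end{proof}

\begin{erem}
The proof uses the regularity theory of perimeter minimisers, so it does not apply as it stands to abstract Markov triples. Nor do we treat $\rho<0$: equation~\eqref{eq-phi} below is parabolic for $k=0$ and elliptic for $k=1$, but would be hyperbolic for $k=-1$.
\end{erem}

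\section{Proof of Theorem~\ref{thm-main}}\label{sec-proof}

In this section the subscripts $\tau,R,\lambda,V$ on a function denote partial derivatives, and
$$
\cD=k\,\partial_\tau^2+(mk+2\kappa)\,\partial_\tau+n\kappa .
$$

\subsection{The model profile}

The function $\omega$ satisfies $4z\omega''+2n\omega'=\omega$. Up to positive constants, $\omega(-u^2)=u^{1-n/2}J_{n/2-1}(u)$ and $\omega'(-u^2)=u^{-n/2}J_{n/2}(u)$. Let $-z_*<0$ be the largest zero of $\omega'$. Then $|\omega|\leq1$ on $(-\infty,0]$, and $\omega(-z_*)<0$ since the zeros of $J_{n/2-1}$ and $J_{n/2}$ interlace. We refer to~\cite{watson} for the classical facts on Bessel functions.

\begin{elem}\label{lem-bessel}
On $(-z_*,\infty)$ the function $r=\omega/(2\omega')$ satisfies $r^2-mr-z>0$. Moreover $r\leq n$ for $z\leq0$ and $r^2\leq nr+z$ for $z\geq0$. In particular $r\leq n+\sqrt{z_+}$.
\end{elem}

\begin{proof}
Let $\Psi=\omega^2-2m\omega\omega'-4z\omega'^2=4\omega'^2(r^2-mr-z)$. If $\omega(z)\leq0$, then $z<0$ and clearly $\Psi(z)>0$. Otherwise $\omega\omega'>0$ between $0$ and $z$. The differential equation gives $2z\Psi'+m\Psi=2m\omega\omega'$, so
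$$
\Psi(z)=m\int_0^1u^{m/2-1}(\omega\omega')(uz)\,du>0 .
$$
Next, $\omega$ is a product of factors $1+z/j^2$ with $j$ real, so that $\omega'^2\geq\omega\omega''$. Hence $r$ is non-decreasing. Since $r(0)=n$ and $2zr'=z+nr-r^2$, the other bounds follow.
\end{proof}

We shall use~\eqref{eq-model} also for values of $\lambda$ which do not correspond to a ball. This avoids boundary cases in the maximum principle. Let
$$
a=1-k\lambda,\qquad z=\beta S^2,\qquad U=2S^ne^{-\Theta}\omega'(z),\qquad\bE=\bV_\tau,\qquad\bar\eta=mC/S .
$$
We have $C^2+kS^2=1$, $C=1-kD$, $S^2=D(1+C)$ and $k\Theta=\kappa(1-aC)$. Differentiating and using the equation of $\omega$, we find
\begin{equation}\label{eq-table}
\begin{aligned}
\bP_R&=(\bar\eta-\kappa aS)\bP+\beta CU,&\qquad U_R&=C\bP-\kappa aSU,&\qquad\bP_\lambda&=-\kappa U_R,\\
\bP_\tau&=-\Theta\bP+\beta SU,&U_\tau&=S\bP-(n+\Theta)U.
\end{aligned}
\end{equation}
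It follows that
\begin{equation}\label{eq-modelpde}
\bV_\lambda=-\kappa U,\qquad\bP_R=\bar\eta\,\bP-\cD\bV .
\end{equation}
The first identity is immediate. For the second one, \eqref{eq-table} gives
\begin{align*}
(\bP_R-\bar\eta\bP)_R&=(\beta C^2+\kappa^2a^2S^2-n\kappa aC)\bP-(k+2\kappa aC)\beta SU,\\
\cD\bP&=\big(k\beta S^2-\kappa\Theta(1+aC)+n\kappa aC\big)\bP+(k+2\kappa aC)\beta SU .
\end{align*}
The sum vanishes, because $\beta+\kappa^2a^2S^2=\kappa\Theta(1+aC)$ both for $k=0$ and $k=1$. We then integrate from $R=0$.

Letting $R\to\ell$ in~\eqref{eq-modelpde} shows that $\int_0^\ell\bP\,dR=h$ for all $\lambda$. When $k=1$ we also have the symmetry
\begin{equation}\label{eq-sym}
\bV(\tau,\pi-R,2-\lambda)=h-\bV(\tau,R,\lambda).
\end{equation}

Given $\tau$ and $R$, we call $\lambda$ \emph{admissible} if $z>-z_*$. The admissible values form an open interval. On it $U>0$, so that $\bV$ is strictly decreasing in $\lambda$, and $r=r(z)=S\bP/U$. We can therefore define a smooth function $G(\tau,R,V)$ by
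$$
G(\tau,R,\bV)=S\bP-C\bE,\qquad\lambda\text{ admissible}.
$$

\begin{elem}[Properties of $G$]\label{lem-G}
If $k=1$, then $G$ is defined on a neighbourhood of $\{0\leq V\leq h\}$. If $k=0$, it is defined on a neighbourhood of $\{0<V\leq h\}$ and extends continuously by $0$ at $V=0$. At $V=\bV$ we have
\begin{gather*}
G_V=mC+\kappa(\lambda-D),\qquad G_R=C\bP+kS\bE,\qquad G_{VV}=-\frac1U,\\
G_{RV}=\frac\bP U-(mk+\kappa)S,\qquad G_{\tau V}=\frac\bE U+\kappa(\lambda-D),\\
K:=-G_{RR}-kG=\frac{\bP^2}U-\frac{m\bP}S-\beta U>0 .
\end{gather*}
\end{elem}

\begin{proof}
Let $\lambda_*(R)<0$ be the left end of the admissible interval. There $U=0$ and $\bP<0$, so $R\mapsto\bV(\tau,R,\lambda_*(R))$ is strictly decreasing. It tends to $h$ as $R\to\ell$, because
$$
\int_R^\ell|\bP(\tau,R',\lambda_*(R))|\,dR'\to0 .
$$
Indeed $|\omega|\leq1$ in this integral; if $k=0$ then $\lambda_*(R)\to0$, and if $k=1$ then $\Theta\geq0$ for $R'\geq\pi/2$. Hence $\bV>h$ at $\lambda_*(R)$. If $k=1$, then $\bV<0$ at the right end by~\eqref{eq-sym}. If $k=0$, then $\bP$, $\bV$ and $\bE$ tend to $0$ as $\lambda\to\infty$, locally uniformly in $(\tau,R)$. This gives the domain of $G$.

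Let $\alpha=mC-\kappa aS^2+C\Theta=mC+\kappa(\lambda-D)$. By~\eqref{eq-table} and $\bE_\lambda=-\kappa(U+U_\tau)$,
$$
S\bP_R-C\bP_\tau=\alpha\bP,\qquad S\bP_\lambda-C\bE_\lambda=\alpha\bV_\lambda .
$$
This yields $G_V$ and $G_R$. Differentiating $G_V(\tau,R,\bV)=\alpha$ in $\lambda$, $R$ and $\tau$ gives the next three formulas. Differentiating the formula for $G_R$ in $R$ gives $K=G_{RV}\bP-C\bP_R-kS\bP_\tau$, which is the stated expression by~\eqref{eq-table}. Finally $K=U(r^2-mr-z)/S^2$ is positive by Lemma~\ref{lem-bessel}.
\end{proof}

\subsection{The deficit and its minimisers}

Write $h\mu_\tau=\phi\,dx$. For a function $\chi$ let $J\chi=\nabla\chi-\chi X$, so that the adjoint of $L$ with respect to $dx$ is $L^*\chi=\dv J\chi$.

\begin{elem}\label{lem-kernel}
The function $\phi$ is smooth and positive on $\R\times M$, and
\begin{equation}\label{eq-phi}
\cD\phi+L^*\phi=0 .
\end{equation}
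It is a smooth function of $\tau$ with values in $L^1(dx)$, and $J\phi$, $J\phi_\tau$ are integrable. Moreover:
\begin{enumerate}
\item if $k=0$, then $\phi_\tau\leq0$, and $|J\phi|^2\leq-2\kappa\phi\,\phi_\tau$ when $X$ is a gradient;
\item if $k=1$, then $|\phi_\tau|/\phi$ is bounded on $(-\infty,\tau_0]\times M$ for every $\tau_0$.
\end{enumerate}
\end{elem}

\begin{proof}
If $k=0$, then $h$ is a multiple of $\kappa^{-n/2}$. Thus~\eqref{eq-phi} is the heat equation and (1) is~\eqref{eq-LY}. Integrability is clear for compact $M$. In the gradient case, \eqref{eq-LY} and conservation of mass give $\|LP_tf\|_1\leq\frac nt\|f\|_1$ and $\|\nabla P_tf\|_1\leq\sqrt{n/(2t)}\,\|f\|_1$ for the reversible measure. The claims then follow from the semigroup property.

Let $k=1$. For a function $\psi$ of $\tau$,
\begin{equation}\label{eq-conj}
e^\kappa\,\cD(e^{-\kappa}\psi)=\psi''+m\psi'-\kappa^2\psi .
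\end{equation}
Moreover $h$ is a multiple of $e^{-\kappa}\kappa^{-m/2}I_{m/2}(\kappa)$. By~\eqref{eq-HW} and Bessel's equation,
\begin{equation}\label{eq-sub}
\cD\big(h\,\EE F(T)\big)=-h\,\EE F'(T)
\end{equation}
when $F(t)=e^{-vt}$. Approximating by polynomials in $e^{-t}$, we obtain~\eqref{eq-sub} in the sense of distributions for compactly supported $F\in C^1[0,\infty)$, and then whenever $F$ and $F'$ are bounded and continuous. For $F(t)=P_tf(o)$ this is the weak form of~\eqref{eq-phi}. This equation is uniformly elliptic on $(-\infty,\tau_0+1]\times M$, and its coefficients are bounded there with their derivatives. We conclude by elliptic regularity, Harnack's inequality and interior gradient estimates.
\end{proof}

For a Borel set $A$ we let
$$
V=\int_A\phi\,dx,\qquad E=V_\tau,\qquad\Pi=h\,\mu_\tau^+(A),
$$
and we define the \emph{deficit}
$$
Z(\tau,R,A)=S\,\Pi-C\,E-G(\tau,R,V).
$$
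If $\lambda$ is the admissible value for which $\bV=V$, then
\begin{equation}\label{eq-xy}
Z=Sx-Cy,\quad Z_R=Cx+kSy,\qquad\text{where}\quad x=\Pi-\bP,\quad y=E-\bE .
\end{equation}
The values $\lambda=D(\varrho)$ are admissible since $z\geq0$ for them. Hence \emph{Theorem~\ref{thm-main} follows if we prove that $Z\geq0$.}

\begin{elem}[Compactness]\label{lem-compact}
Let $\varepsilon_0>0$ and let $\tau$ stay in a compact interval. On the set $\{Z\leq-\varepsilon_0\}$ the radius $R$ is bounded away from $0$, and also from $\pi$ if $k=1$. Every sequence in this set with bounded $R$ has a subsequence which converges, almost everywhere as regards $1_A$, and $Z$ is lower semicontinuous along it.
\end{elem}

\begin{proof}
By Lemma~\ref{lem-kernel}, $E\leq c_0V$ for some $c_0\geq0$. Fix $\lambda<0$ such that $m+\kappa\lambda\leq-c_0$ on the interval. It is admissible for small $R$. Since $G$ is concave in $V$,
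\begin{equation}\label{eq-tangent}
G(\tau,R,V)\leq S\bP-C\bE+\big(mC+\kappa(\lambda-D)\big)(V-\bV).
\end{equation}
As $R\to0$ the quantities $\bP,\bV,\bE$ tend to $0$. Thus $G\leq-c_0V+o(1)$ and $Z\geq-o(1)$, uniformly in $A$. If $k=1$, then $Z(\tau,\pi-R,M\setminus A)=Z(\tau,R,A)$ by~\eqref{eq-sym}, which takes care of $R\to\pi$.

Along a sequence as in the statement, $\Pi$ is therefore bounded. We conclude by local compactness in $BV$, lower semicontinuity of the perimeter, and continuity of $V$ and $E$.
\end{proof}

Below, derivatives of $\Pi$ and $Z$ in $\tau$ are taken at fixed $A$, under the integral sign.

\begin{elem}[Second variation]\label{lem-var}
Fix $\tau$ and $\varepsilon\geq0$, and assume that $(R,A)$ minimises $Z+\varepsilon hR$. If $M$ is not compact, assume also that $\phi_\tau$ is integrable on the reduced boundary of $A$. Then there is $\eta\in\R$ such that
\begin{equation}\label{eq-first}
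S(\eta\Pi-\cD V)-C\,\Pi_\tau=G_V\Pi
\end{equation}
and $Q_0+2\sigma Q_1+\sigma^2Z_{RR}\geq0$ for all $\sigma\in\R$, where
\begin{align*}
Q_0&=-S\Big(\cD\Pi+\Big(mk+\frac{\eta^2}m\Big)\Pi\Big)+C\,(\cD V)_\tau+G_V\,\cD V-G_{VV}\Pi^2,\\
Q_1&=C(\eta\Pi-\cD V)+kS\,\Pi_\tau-G_{RV}\Pi .
\end{align*}
\end{elem}

\begin{proof}
If $\Pi=0$, then $A$ or its complement is negligible. Then $\cD V=0$ and the statement reduces to $Z_{RR}\geq0$. We now assume that $\Pi>0$, so that $0<V<h$.

Under local modifications, $A$ minimises the weighted perimeter up to a multiple of the modified volume. The regularity theory of such almost minimisers applies, see~\cite[Part~III]{maggi} and~\cite{morgan}. It shows that the reduced boundary $\Sigma$ is a hypersurface with H\"older continuous normal, that its area in small balls of radius $s$ is locally $O(s^{\dim M-1})$, and that $\overline\Sigma\setminus\Sigma$ is a closed set of dimension at most $\dim M-8$. By its Euler-Lagrange equation, $\Sigma$ is smooth.

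Near $\Sigma$ let $d$ be the signed distance, negative in $A$, and let $N=\nabla d$ and $H=Ld$. For every function $\chi$,
$$
\dv(\chi N)=H\chi+J\chi\cdot N .
$$
Given $\zeta\in C_c^\infty(\Sigma)$, move $\Sigma$ to $\exp(s\zeta N)$. The first two derivatives of $\int_A\chi$ at $s=0$ are $\int_\Sigma\zeta\chi$ and $\int_\Sigma\zeta^2\dv(\chi N)$. Those of $\Pi$ are $\int_\Sigma\zeta\dv(\phi N)$ and
\begin{multline*}
\int_\Sigma|\nabla\zeta|^2\phi+\zeta^2\dv\big(\dv(\phi N)N\big)\\
=\int_\Sigma|\nabla\zeta|^2\phi+\nabla(\zeta^2)\cdot J\phi+\zeta^2\big(L^*\phi-\Gamma_2(d)\phi+H\dv(\phi N)\big).
\end{multline*}
To get the last line we used that $\dv((J\phi\cdot N)N)$ is $L^*\phi$ minus the divergence on $\Sigma$ of the tangential part of $J\phi$.

Now take $\chi=C\phi_\tau+G_V\phi$. The first variation gives $S\dv(\phi N)=\chi$ on $\Sigma$. Hence the terms $SH\dv(\phi N)$ and $H\chi$ cancel in the second variation. Moving at the same time $R$ to $R+\sigma s$, we obtain
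\begin{multline}\label{eq-second}
0\leq S\int_\Sigma\Big[|\nabla\zeta|^2\phi+\nabla(\zeta^2)\cdot J\phi+\zeta^2\big(L^*\phi-\Gamma_2(d)\phi\big)\Big]-\int_\Sigma\zeta^2J\chi\cdot N-G_{VV}\Big(\int_\Sigma\zeta\phi\Big)^2\\
+2\sigma\int_\Sigma\zeta\big[C\dv(\phi N)+kS\phi_\tau-G_{RV}\phi\big]+\sigma^2Z_{RR}.
\end{multline}

By Lemma~\ref{lem-kernel}, the functions $\phi$, $\phi_\tau$, $L^*\phi$ and $|J\phi|$ are integrable on $\Sigma$. So is $H\phi=\chi/S-J\phi\cdot N$. Let $\eta=\Pi^{-1}\int_\Sigma H\phi$. The divergence theorem and~\eqref{eq-phi} give $\int_\Sigma\dv(\phi N)=\eta\Pi-\cD V$, whence~\eqref{eq-first}.

In~\eqref{eq-second} we bound $\Gamma_2(d)$ from below by $mk+(2\eta H-\eta^2)/m$, using~\eqref{eq-dist}, and we let $\zeta$ tend to $1$ in two steps. First, the bounds on the area and on the singular set give, as in~\cite{SZ}, cut-off functions $0\leq\zeta_j\leq1$ which vanish near the singular set, tend to $1$, and have gradients tending to $0$ in $L^2$ on bounded parts of $\Sigma$. So we may take for $\zeta$ the restriction of any function in $C_c^\infty(M)$, and then $\int_\Sigma\zeta^2J\chi\cdot N=\int_A\dv(\zeta^2J\chi)$. Second, by completeness we can let $\zeta\to1$ boundedly with $\|\nabla\zeta\|_\infty\to0$. The last integral tends to $\int_AL^*\chi=-C(\cD V)_\tau-G_V\cD V$, and $\int_\Sigma L^*\phi=-\cD\Pi$. The lemma follows.
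\end{proof}

\subsection{The main computation}

\begin{eprop}\label{prop-key}
Under the assumptions of Lemma~\ref{lem-var}, suppose that $Z<0$, and use the notation~\eqref{eq-xy}.
\begin{enumerate}
\item If $k=0$, then $\displaystyle\cD Z\leq2\kappa Z+\frac{mx}R+\frac{x^2}U$.
\item If $k=1$ and $\varepsilon=0$, then for every complex number $s=s_1+is_2$
$$
\cD Z+2s_2Z_{R\tau}+s_2^2Z_{RR}\leq2(1+s_1)(Z_\tau+\kappa Z)+q(s)\,Z,
$$
where, with $w=x+iy$,
$$
q(s)=(m-1)|1+s|^2+\frac{\kappa^2U^2|s|^2-|w-s(\bP+i\kappa aU)|^2}{U\,|Z|} .
$$
\end{enumerate}
\end{eprop}

\begin{proof}
If $k=0$ then $V>0$, since $Z=0$ for negligible $A$. So $\lambda$ is well defined in all cases. We write $\equiv$ for equality up to a function of $(\tau,R,V)$ only. By the chain rule and $(\cD V)_\tau=\cD E+2\kappa E+n\kappa V$,
\begin{align*}
Q_0+\cD Z&\equiv-S\Big(mk+\frac{\eta^2}m\Big)\Pi+2(\kappa C-kG_{\tau V})E-G_{VV}(\Pi^2+kE^2),\\
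Q_1-kZ_\tau&\equiv(C\eta-G_{RV})\Pi+\big(kG_V-(mk+2\kappa)C\big)E,\\
Z_{R\tau}&\equiv(S\eta-G_V)\Pi-\big((m+2\kappa)S+G_{RV}\big)E\qquad(k=1).
\end{align*}
The last line uses~\eqref{eq-first}.

The omitted functions can be read on the model. For fixed $\lambda$ let
$$
\bar Z(\tau,R,u)=S(R)\bP(\tau,u,\lambda)-C(R)\bE(\tau,u,\lambda)-G\big(\tau,R,\bV(\tau,u,\lambda)\big).
$$
By Lemma~\ref{lem-G}, $\bar Z$ and its first derivatives vanish on $\{u=R\}$. Hence on this set
$$
\cD\bar Z=\bar Z_{R\tau}=0,\qquad\bar Z_{uu}=-\bar Z_{Ru}=\bar Z_{RR}=K .
$$
Now replace $V,\Pi,\eta$ by $\bV,\bP,\bar\eta$, and use~\eqref{eq-modelpde} and $\bar\eta_R=-mk-\bar\eta^2/m$. Then~\eqref{eq-first} becomes $\bar Z_u=0$, which is true; $Q_0$ becomes $\bar Z_{uu}-\bar\eta\bar Z_u=K$; and $Q_1$ becomes $\bar Z_{Ru}=-K$.

We subtract the identities for the model from those for $A$, and insert the derivatives of $G$ given by Lemma~\ref{lem-G}. With $\xi=\eta-\bar\eta$ we obtain
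\begin{align*}
Q_0+\cD Z&=K-\frac{mx}S+2\kappa ay+\frac{2\bP x+x^2+ky^2}U-2C\xi\Pi-\frac Sm\xi^2\Pi,\\
Q_1&=-K+kZ_\tau+\kappa Z+\Big(\frac mS-\frac\bP U\Big)x-\kappa ay+C\xi\Pi,\\
Z_{R\tau}&=-\kappa Z_R+\kappa ax-\frac\bP Uy+S\xi\Pi\qquad(k=1).
\end{align*}
Also $Z_{RR}=K-kZ$. For $k=0$, statement (1) now follows from Lemma~\ref{lem-var} with $\sigma=1$.

Let $k=1$ and $\varepsilon=0$, so that $Z_R=0$, and take $\sigma=1+s_1$. By Lemma~\ref{lem-var}, the left-hand side in (2) is at most
$$
(Q_0+\cD Z)+2\sigma Q_1+2s_2Z_{R\tau}+|1+s|^2Z_{RR}.
$$
In this sum the terms in $K$ add up to $K|s|^2$. Those in $\xi$ add up to
$$
2(s_1C+s_2S)\xi\Pi-\frac Sm\xi^2\Pi\leq\frac mS|s|^2(\bP+x).
$$
With the value of $K$, the sum is therefore at most
$$
2\sigma(Z_\tau+\kappa Z)+|1+s|^2\Big(\frac{mx}S-Z\Big)+\frac{|w-s\bP|^2}U+2\kappa a(s_2x-s_1y)-\beta U|s|^2 .
$$
Since $Z_R=0$ we have $x=SZ$. Since $\beta=\kappa^2(1-a^2)$, the last three terms are equal to
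$$
\frac{|w-s(\bP+i\kappa aU)|^2}U-\kappa^2U|s|^2 .
$$
This proves (2).
\end{proof}

\subsection{Conclusion in non-negative curvature}\label{sec-flat}

Let $k=0$. For $\lambda=\varrho^2/2$, polar coordinates give
\begin{equation}\label{eq-plane}
\bV=c_n\iint_{(u-\varrho)^2+v^2<R^2,\ v>0}e^{-\kappa(u^2+v^2)/2}\,v^{n-2}\,du\,dv,
\end{equation}
and $\bP$ is the integral of the same density over the half circle. Three facts follow.
\begin{itemize}
\item We have $0\leq-\bE\leq-h_\tau=nh/2$.
\item We have $\bE\to0$ as $\varrho-R\to\infty$, locally uniformly in $\tau$.
\item If $R\to\infty$ with $\bV=V\in(0,h)$ fixed, then the half circle tends to a vertical half line and $\bP\to\sqrt\kappa\,h\,\cI(V/h)$.
\end{itemize}
By Lemma~\ref{lem-G}, $G$ is concave in $R$. It thus lies below its tangent $R\mapsto R\bP-\bE$ taken at any other radius. Sending that radius to infinity gives $G\leq R\sqrt\kappa\,h\,\cI(V/h)+nh/2$, and by continuity this holds for $0\leq V\leq h$. Together with~\eqref{eq-BL} and $E\leq0$, this yields
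\begin{equation}\label{eq-apriori0}
Z\geq-nh/2 .
\end{equation}

Assume that $Z/h=-3\varepsilon_0<0$ at some point $(\tau_0,R_0,A_0)$. For $0<\varepsilon\leq\varepsilon_0/R_0$ we consider
$$
W=\frac1\kappa\Big(\frac Zh+\varepsilon R+\varepsilon_0\Big),\qquad\tau\geq\tau_0 .
$$
The set where $W\leq-\varepsilon_0e^{-\tau_0}$ is not empty. On it, by~\eqref{eq-apriori0} and Lemma~\ref{lem-compact}, we have $\tau\leq\tau_1$ and $R_1\leq R\leq n/(2\varepsilon)$, where $\tau_1$ and $R_1>0$ do not depend on $\varepsilon$. So $W$ attains a negative minimum at some point $(\tau,R,A)$.

Minimality in $R$ gives $x=-\varepsilon h$. Therefore $\kappa W=\varepsilon_0-y/h$, and $-\bE\geq y>\varepsilon_0h$. Letting $\varrho=\sqrt{2\lambda_+}$, the second fact above shows that $\varrho-R\leq c$, with $c$ independent of $\varepsilon$.

Minimality in $\tau$ bounds the right difference quotients of $\Pi$ from below. Since $\phi$ is non-increasing in $\tau$, Fatou's lemma shows that $\phi_\tau$ is integrable on the reduced boundary and that $W_\tau\geq0$. As $\cD Z=2\kappa h(Z/h)_\tau$, this means that
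$$
\cD Z\geq2\kappa(\varepsilon_0h-y).
$$
On the other hand $\Pi\geq0$ gives $\varepsilon h\leq\bP$, so by Lemma~\ref{lem-bessel}
$$
\frac{x^2}U\leq\varepsilon h\,\frac rR\leq\varepsilon h\Big(\frac nR+\kappa\varrho\Big).
$$
Proposition~\ref{prop-key} then gives $\cD Z\leq-2\kappa y+\varepsilon h\,(1/R+\kappa\varrho-2\kappa R)$. Hence
$$
2\kappa\varepsilon_0\leq\varepsilon\,(1/R_1+\kappa c),
$$
which is false for small $\varepsilon$. This proves the theorem for $k=0$.

\subsection{Conclusion in positive curvature}

Let $k=1$. We begin with a rough bound for small time, which plays the role of~\eqref{eq-apriori0}. By Laplace's method, $h$ is of order $\kappa^{-n/2}$ and $h_\tau=O(h)$ for $\tau\geq0$.

\begin{elem}\label{lem-apriori}
For every $\tau_0$, the deficit $Z$ is bounded from below on $\{\tau\leq\tau_0\}$. For every $\theta\in(0,1/2)$ there is $c_\theta$ such that $Z\geq-c_\theta\kappa^\theta h$ on $\{\tau\geq1\}$.
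\end{elem}

\begin{proof}
The first claim follows from~\eqref{eq-tangent} with $\lambda=0$ and from Lemma~\ref{lem-kernel}. For the second one we prove that, uniformly in $A$, $R$ and $\tau\geq1$,
$$
G\leq S\sqrt\kappa\,h\,\cI(V/h)+O(h),\qquad E=O(h),\qquad\Pi\geq\sqrt\kappa\,h\,\cI(V/h)-O(\kappa^\theta h).
$$

\emph{The bound on $G$.} Let $g(V)$ and $g_1(V)$ be the values of $G$ and $G_R$ at $R=\pi/2$. They are the values of $\bP$ and $\bE$ at this radius. Since $G_{RR}+G\leq0$, we have $G\leq Sg-Cg_1$. At $R=\pi/2$ we have $z\leq\kappa^2$, so Lemmas~\ref{lem-bessel} and~\ref{lem-G} give
$$
gg''=-r\geq-(\kappa+n),\qquad g_1'=r-m-\kappa\leq1 .
$$
When $\bV=0$ we must have $\omega(z)<0$, since otherwise $\bP$ would be positive at all smaller radii. Thus $g(0)<0$, and $g(h)<0$ by symmetry.

The function $j(V)=\sqrt{\kappa+n}\,h\,\cI(V/h)$ satisfies $jj''=-(\kappa+n)$. At a positive maximum of $g-j$ we would get $g''>j''$, which is impossible. Hence $g\leq j$.

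When $\bV=0$ we also have $a<-1$. For all radii up to $\pi/2$ we then have $\Theta\geq\kappa$ and $-z_*<z\leq0$, so $g_1(0)=O(\kappa e^{-\kappa})$ by~\eqref{eq-table}. By symmetry $g_1(h)=h_\tau-g_1(0)$. Since $g_1'\leq1$, it follows that $g_1=O(h)$ on $[0,h]$. The bound on $G$ is proved.

\emph{Moments of $T$.} Hankel's expansion of $I_\nu(\kappa)$ is locally uniform in the complex parameter $\nu$. It gives
$$
\log\EE\,e^{-vT}=-\frac v{2\kappa}-\frac v{4\kappa^2}+O(\kappa^{-3})
$$
for $v$ in a fixed disc around $0$. By Cauchy's formula, $Y=2\kappa T$ has mean $1+O(1/\kappa)$ and variance $O(1/\kappa)$. Thus $\EE|Y-1|=O(\kappa^{-1/2})$. Next, we integrate~\eqref{eq-HW} in $v$ and use $2\nu I_\nu=\kappa(I_{\nu-1}-I_{\nu+1})$, to get
$$
\EE\,\frac1T=\frac\kappa{I_{m/2}(\kappa)}\int_{m/2-1}^{m/2+1}I_\nu(\kappa)\,d\nu=O(\kappa).
$$

\emph{The bound on $E$.} For $0\leq f\leq1$ let $F(t)=P_tf(o)$. By~\eqref{eq-LY} applied to $f$ and $1-f$, we have $|F'(t)|\leq n/(2t)$. If $f$ is smooth, \eqref{eq-sub} shows that $u(\tau)=\EE F(T)$ satisfies
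$$
u''+bu'=O(\kappa),\qquad b=m+2\kappa+2h_\tau/h .
$$
Here $b\geq m$ and $b=2\kappa+O(1)$. Moreover $|u'|\leq1$ at some point of $[0,1]$, since $0\leq u\leq1$. Hence $u'=O(1)$ for $\tau\geq1$, uniformly in $f$. This extends to $f=1_A$ and gives $E=O(h)$.

\emph{The bound on $\Pi$.} Take $f=1_A$. Then $|F(T)-F(1/(2\kappa))|\leq\min(1,\frac n2|\log Y|)$, which is at most a constant times $|Y-1|$. So $\EE|F(T)-V/h|=O(\kappa^{-1/2})$. Averaging~\eqref{eq-BL} over $T$ gives
$$
\frac\Pi h\geq\sqrt\kappa\,\EE\big[Y^{-1/2}\,\cI(F(T))\big]\geq\sqrt\kappa\,\EE\big[(1-|Y-1|)\,\cI(F(T))\big].
$$
We conclude since $\cI$ is H\"older continuous with exponent $1-2\theta$.
\end{proof}

We assume for the moment that $n>2$, that is, $m>1$.

Suppose that a smooth positive function $\psi(\tau)$ satisfies $\psi\geq-e^\kappa Z$ for all $R$, $A$ and all $\tau$ in an open interval, with equality at some point. We call this a \emph{contact point}. There $Z+e^{-\kappa}\psi$ vanishes together with its gradient in $(\tau,R)$, and its Hessian is non-negative. By~\eqref{eq-conj} and Proposition~\ref{prop-key},
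\begin{equation}\label{eq-contact}
\psi''+m\psi'-\kappa^2\psi\geq2(1+s_1)\psi'+q(s)\psi\qquad\text{for all }s\in\mathbb C .
\end{equation}
Let $\delta=-Z>0$. Since $Z_R=0$ and $\Pi\geq0$,
\begin{equation}\label{eq-w}
w=\delta(-S+iC),\qquad\delta S\leq\bP .
\end{equation}

\emph{Step 1: the choice of $s$ for large $\kappa$.} Let $c=(m-1)/(32n)$. We claim that at a contact point with $\kappa\geq32n$ and $\psi>1$, there is $s$ such that
\begin{equation}\label{eq-choice}
1+s_1\geq0,\qquad q(s)\geq-\kappa,\qquad\tfrac32\kappa(1+s_1)+q(s)\geq c\kappa .
\end{equation}
If $r\leq\kappa S^2$ we take $s=0$. Indeed $q(0)\geq-\delta/U\geq-r/S^2\geq-\kappa$ by~\eqref{eq-w}. If $r>\kappa S^2$ we distinguish two cases.
\begin{itemize}
\item If $|a|\leq1$, then $z\geq0$ and we take $s=w/\bP$. This gives
$$
q(s)=(m-1)|1+s|^2+\frac{z|s|}{Sr}.
$$
\item If $|a|>1$, then $z<0$ and $r\leq n$. Moreover $1<\psi=e^\kappa\delta\leq e^\kappa\bP/S\leq e^{\kappa aC}$, so that $aC>0$. We take $s=w/(\bP+i\kappa aU)$. This gives
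$$
q(s)\geq(m-1)|1+s|^2,\qquad s_1=\delta\,\frac{\kappa aCU-S\bP}{\bP^2+\kappa^2a^2U^2}.
$$
\end{itemize}
In both cases $q(s)\geq0$ and $-s_1\leq S|s|\leq1$. So~\eqref{eq-choice} holds if $s_1\geq-1/2$. Otherwise $|s|\geq1/(2S)$. If $r\geq2n$, then we are in the first case and $z\geq r^2/2$ by Lemma~\ref{lem-bessel}, so that $q(s)\geq r/(4S^2)\geq\kappa/4$. If $r<2n$, then $|s|^2\geq\kappa/(8n)\geq4$, so that $q(s)\geq(m-1)|s|^2/4\geq c\kappa$. The claim is proved.

\smallskip
\emph{Step 2: $-e^\kappa Z$ is bounded from above.} Let $\psi_1=\kappa^{c/4-n/2}e^\kappa$. Then
$$
\psi_1''+m\psi_1'-\kappa^2\psi_1=\big(c\kappa/2+O(1)\big)\psi_1 .
$$
Choose $\tau_0\geq\log(32n)$ such that, for $\tau\geq\tau_0$, this is less than $c\kappa\psi_1$ and $\psi_1'\geq\frac34\kappa\psi_1$. By Lemma~\ref{lem-apriori} there is $c_1>1$ such that $-e^\kappa Z\leq c_1$ for $\tau\leq\tau_0$. Suppose that
$$
\varepsilon_1=\sup_{\tau\geq\tau_0,\,R,\,A}\frac{-e^\kappa Z-c_1}{\psi_1}>0 .
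$$
By Lemma~\ref{lem-apriori} with $\theta=c/8$ and Lemma~\ref{lem-compact}, the supremum is attained, at some $\tau>\tau_0$. This is a contact point for $\psi=c_1+\varepsilon_1\psi_1$. For $s$ as in~\eqref{eq-choice}, both functions $c_1$ and $\psi_1$ satisfy the strict inequality opposite to~\eqref{eq-contact}. So does $\psi$, which is a contradiction. Hence $-e^\kappa Z\leq c_1$ everywhere.

\smallskip
\emph{Step 3: $Z\geq0$.} Suppose not, and let $\vartheta>0$ be small. By Step~2 and Lemma~\ref{lem-compact}, some positive multiple $\psi$ of $\cosh(\vartheta\tau)$ has a contact point. There we take $s=w/(\bP+i\kappa aU)$, so that $q(s)\geq(m-1)(1+s_1)^2$. Since $|\psi'|\leq\vartheta\psi$, the right-hand side of~\eqref{eq-contact} is at least $-\vartheta^2\psi/(m-1)$. Therefore
$$
e^{2\tau}\leq m\vartheta\Big(\frac\vartheta{m-1}+\tanh(\vartheta\tau)\Big).
$$
For small $\vartheta$, the right-hand side is negative when $\tau\leq-2/(m-1)$, and it is less than $e^{-4/(m-1)}$ for all $\tau$. This is a contradiction, and the theorem is proved for $n>2$.

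\smallskip
If $n=2$, then $(n'-1)L$ satisfies $CD(n'-1,n')$ for all $n'>2$. We apply the theorem to this operator and let $n'\to2$. The laws of $T$ converge weakly by~\eqref{eq-HW}. Hence the functions $\phi$ converge as distributions, and then locally in $C^1$ on $\R\times M$ by elliptic estimates. We keep $\varrho$ fixed and adjust $R$ so that the measures agree. Then all terms of~\eqref{eq-main} pass to the limit. The proof of Theorem~\ref{thm-main} is complete.\qed

\section{Applications to invariant measures and ultracontractive estimates}\label{sec-appli}

In this section $M$ is compact, $X$ is any vector field, and $L$ satisfies $CD(n-1,n)$. The semigroup has a unique invariant probability measure $\mu$, which has a smooth positive density, and $P_tf\to\int f\,d\mu$ for continuous $f$. In general $\mu$ is not explicit, and no curvature bound is assumed for the weighted manifold $(M,\mu)$.

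Let $\bar\mu$ be the probability measure on $[0,\pi]$ with density proportional to $\sin^mR$. The spherical profile $\cI_n$ is defined by letting $\cI_n(\bar\mu([0,R]))$ be the value of this density at $R$.

\subsection{L\'evy-Gromov inequality without reversibility}

\begin{ecor}\label{cor-LG}
For every Borel set $A$, we have $\mu^+(A)\geq\cI_n(\mu(A))$.
\end{ecor}

\begin{proof}
We may assume that $A$ has finite perimeter and that $0<\mu(A)<1$. Let $\tau\to-\infty$. By~\eqref{eq-HW}, $T\to\infty$ in probability, so $\mu_\tau\to\mu$ weakly. By elliptic estimates for~\eqref{eq-phi}, the densities converge uniformly and their derivatives in $\tau$ tend to $0$. Apply~\eqref{eq-main} to the model ball with $\varrho=0$. Its radius tends to the $R$ such that $\bar\mu([0,R])=\mu(A)$, and the last term of~\eqref{eq-main} tends to $0$.
\end{proof}

\subsection{Optimal ultracontractive estimates}

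Let $\bar p_t$ be the density with respect to $\bar\mu$, at time $t$, of the diffusion on $[0,\pi]$ with generator $\partial_R^2+m\cot R\,\partial_R$ started at $0$. For integer $n$ it is the heat kernel of $\mathbb S^n$ with respect to the normalised volume. It is classical that $\partial_R\bar p_t<0$ on $(0,\pi)$.

\begin{ecor}\label{cor-ultra}
For every $t>0$ and every $f\geq0$ with $\int f\,d\mu=1$,
\begin{equation}\label{eq-ultra}
\bar p_t(\pi)\leq P_tf\leq\bar p_t(0).
\end{equation}
\end{ecor}

On the sphere, neither bound can be improved for any $t$. The proof is the symmetrisation argument used by P.~B\'erard and S.~Gallot for the Laplacian, see~\cite{berard}. We give it in a form which only uses the invariance of $\mu$.

\begin{proof}
We may assume that $f$ is smooth and positive. Let $u=P_tf$, $\bar u=\bar p_{t+\varepsilon}$ and
$$
\Psi(t,c)=\int(u-c)_+\,d\mu,\qquad\bar\Psi(t,c)=\int(\bar u-c)_+\,d\bar\mu .
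$$
By Jensen's inequality $\bar\Psi\geq(1-c)_+$. At $t=0$ we have $\Psi=(1-c)_+$ for $c\notin[\min f,\max f]$. On this interval $\Psi\leq1-\min f$, whereas $\bar\Psi\to1$ uniformly as $\varepsilon\to0$. So $\Psi\leq\bar\Psi$ at $t=0$ for small $\varepsilon$. It suffices to show that this persists. Indeed~\eqref{eq-ultra} then follows by taking $c=\max\bar u$ and $c=\min\bar u$, and letting $\varepsilon\to0$.

If it does not persist, then for some $\varepsilon',t_0>0$ the function $\Psi-\bar\Psi-\varepsilon't$ has a positive maximum on $[0,t_0]\times\R$, at a point $(t,c)$ with $t>0$. In the variable $c$, the function $\Psi$ is convex and $\bar\Psi$ is $C^1$. Hence $\mu(u=c)=0$ and $\mu(u>c)=\bar\mu(\bar u>c)$. Call this number $v$. We have $0<v<1$, since otherwise $\Psi=(1-c)_+$. So $\bar\Psi$ is smooth near $(t,c)$, and a direct computation gives
$$
-\partial_t\bar\Psi\;\partial_c^2\bar\Psi=\cI_n(v)^2 .
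$$

Let $\Phi_s''(b)=s^{-2}(s-|b-c|)_+$ with $\Phi_s'(-\infty)=0$, and let $s\to0$. The second differences in $c$ at the maximum give
$$
\limsup\int\Phi_s''(u)\,d\mu\leq\partial_c^2\bar\Psi .
$$
The co-area formula and Corollary~\ref{cor-LG} give
$$
\liminf\int\Phi_s''(u)|\nabla u|\,d\mu\geq\cI_n(v).
$$
Since $\int L\Phi_s(u)\,d\mu=0$, we also have
$$
\int\Phi_s''(u)|\nabla u|^2d\mu=-\int\Phi_s'(u)\,Lu\,d\mu\longrightarrow-\partial_t\Psi .
$$
By the Cauchy-Schwarz inequality, $\partial_t\Psi\leq\partial_t\bar\Psi$. But $\partial_t\Psi\geq\partial_t\bar\Psi+\varepsilon'$ at the maximum, which is a contradiction.
\end{proof}

\section{Comparison with earlier bounds}\label{sec-comp}

\subsection{Comparison with the Bakry-Ledoux inequality}

Let $k=0$, and let $R\to\infty$ in~\eqref{eq-main} at fixed measure. By Section~\ref{sec-flat} the limit is~\eqref{eq-BL}. This is not a new proof of~\eqref{eq-BL}, which we have used to start the maximum principle.

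The improvement is strict. Since $G_R=\bP$ and $G_{RR}<0$, every model ball has a larger perimeter than the half-space of the same measure. Hence~\eqref{eq-main} is stronger than~\eqref{eq-BL} whenever the measure of $A$ and its time derivative are those of a model ball. For a centred ball of small measure $v$, the lower bound on $\sqrt t\,\mathrm{Per}_t(A)$ is of order $v^{1-1/n}$ instead of $v\sqrt{\log(1/v)}$.

\subsection{Comparison with Brendle's inequality}

Let $L=\Delta$ on an $n$-dimensional manifold with non-negative Ricci curvature and asymptotic volume ratio $\theta>0$. By a theorem of P.~Li~\cite{li}, $(4\pi t)^{n/2}$ times the heat kernel tends to $1/\theta$ as $t\to\infty$. By~\eqref{eq-LY} the convergence is monotone.

Let $A$ be a bounded set of finite perimeter and positive volume. Then $(4\pi t)^{n/2}\mu_\tau(A)$ tends to $\mathrm{vol}(A)/\theta$, so its derivative in $\tau$ tends to $0$ along a sequence. The centred model ball of the same measure tends to the ball of volume $\mathrm{vol}(A)/\theta$, and the corresponding derivative tends to $0$ as well. Multiplying~\eqref{eq-main} by $(4\pi t)^{n/2}$, we get in the limit
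$$
\mathrm{Per}(A)\geq n\,(\theta b_n)^{1/n}\,\mathrm{vol}(A)^{1-1/n},
$$
where $b_n$ is the volume of the unit ball of $\R^n$. This is the inequality of~\cite{brendle}. It is void when $\theta=0$, while~\eqref{eq-main} does not require any volume growth.

\subsection{Comparison with the estimates derived from the Li-Yau inequality}

Under $CD(\rho,n)$ with $\rho>0$, it is shown in~\cite[Section~4.1]{BBG} that $|P_tf-1|=O(e^{-\rho t})$ for large $t$, uniformly over probability densities $f$. It is also observed there that the method cannot give a better rate. Now $\bar p_t(0)-1$ and $1-\bar p_t(\pi)$ are both equivalent to $(n+1)e^{-nt}$. After scaling, Corollary~\ref{cor-ultra} therefore gives
$$
|P_tf-1|\leq\big(n+1+o(1)\big)\,e^{-\frac{\rho n}{n-1}t},\qquad t\to\infty,
$$
whether or not the diffusion is reversible. Both the rate and the constant are attained on the sphere.

\end{document}
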